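\documentclass[12pt,a4paper,leqno]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumitem}

\newlist{conditions}{enumerate}{1}
\setlist[conditions]{label=\normalfont(\alph*)}
\newcommand{\CB}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SB}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

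\title{The Oka--Weil theorem for maps into rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a compact holomorphically convex subset of a complex nonsingular affine variety $X$, and let $Y$ be a nonsingular projective variety that is rational or, more generally, retract rational. We prove that a holomorphic map $f\colon K\to Y$ is a uniform limit of regular maps $K\to Y$ if and only if the complex cobordism class of its graph is the restriction of an algebraic class on $X\times Y$. For $X=\CB^n$ the condition is purely topological: the graph of $f$ must be cobordant to that of a constant map. The approximation can be combined with interpolation on subvarieties, and in this form the theorem characterizes retract rational varieties.
\end{abstract}

\section{Introduction}\label{sec:1}

All varieties considered below are complex and quasiprojective. An \emph{algebraic manifold} is an irreducible nonsingular variety, and a \emph{regular map} is a morphism of varieties. The topology is the Euclidean one, except where the Zariski topology is named.

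An algebraic manifold $Y$ is \emph{retract rational} if the identity map of some nonempty Zariski open subset of $Y$ factors, by regular maps, through a Zariski open subset of an affine space. Rational and stably rational manifolds have this property. Among them are connected linear algebraic groups, flag manifolds, quadrics, toric manifolds, and all their blowups and Zariski open subsets.

We use the terminology of Bochnak and Kucharz \cite{BK}. Let $K$ be a nonempty compact subset of an algebraic manifold $X$. A map $K\to Y$ is \emph{holomorphic} if it extends holomorphically to a neighborhood of $K$, and \emph{regular} if it extends to a regular map on a Zariski neighborhood of $K$. It \emph{can be approximated by regular maps} if it is a uniform limit of regular maps $K\to Y$, that is, of rational maps whose domains contain $K$.

Let $\MU^*$ denote complex cobordism. A proper holomorphic map $Z\to M$ of complex manifolds, with $\dim M-\dim Z=k$, has a class in $\MU^{2k}(M)$, see \cite{Qu}. If $M$ is an algebraic manifold, the classes of proper regular maps from algebraic manifolds generate the subgroup $\MU^{2k}_{\alg}(M)$ of \emph{algebraic classes}. By resolution of singularities, every algebraic class on a Zariski open subset of $M$ extends to an algebraic class on $M$. We define $\MU^*(K\times Y)$ as the direct limit of the groups $\MU^*(U\times Y)$ over the neighborhoods $U$ of $K$, and call an element of it \emph{algebraic} if it is the restriction of an algebraic class on $X\times Y$. When $Y$ is a point, this defines algebraic classes in $\MU^*(K)$. The graph of a holomorphic map $f\colon K\to Y$ has a class
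\[
[f]\in\MU^{2p}(K\times Y),\qquad p=\dim Y.
\]
It is the pullback of the class of the diagonal of $Y$, so it depends only on the homotopy class of $f$.

Our main result says that this class is the only obstruction to approximation.

\begin{theorem}\label{th-main}
Let $K$ be a compact holomorphically convex subset of an affine algebraic manifold $X$, and let $Y$ be a retract rational projective manifold. For a holomorphic map $f\colon K\to Y$, the following are equivalent:
\begin{conditions}
\item $f$ can be approximated by regular maps.
\item $f$ is homotopic to a regular map $K\to Y$.
\item The class $[f]\in\MU^*(K\times Y)$ is algebraic.
\end{conditions}
\end{theorem}

Projectivity is no restriction, since condition (a) does not change when the target is replaced by a nonsingular projective compactification. In the classical setting of polynomially convex sets we obtain a topological criterion.

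\begin{corollary}\label{cor-affine}
In Theorem~\ref{th-main}, suppose that $X$ is $\CB^n$ or an affine Zariski open subset of $\CB^n$. Then $f$ can be approximated by regular maps if and only if $[f]$ equals the class of a constant map.
\end{corollary}

A projective manifold is \emph{cellular} if it has a filtration by closed subvarieties whose successive differences are affine spaces. Flag manifolds and projective toric manifolds are cellular.

\begin{corollary}\label{cor-cell}
In Theorem~\ref{th-main}, suppose that $Y$ is cellular. Then $f$ can be approximated by regular maps if and only if $f^*(\MU^{2k}(Y))$ consists of algebraic classes for every $k$. If $\dim X\le5$, this holds if and only if the elements of $f^*(H^2(Y;\Z))$ and $f^*(H^4(Y;\Z))$ are restrictions of classes of algebraic cycles on $X$.
\end{corollary}

Once interpolation is included, the hypothesis on $Y$ is the best possible.

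\begin{theorem}\label{th-interp}
For a projective algebraic manifold $Y$, the following are equivalent:
\begin{conditions}
\item $Y$ is retract rational.
\item Let $X$ and $K$ be as in Theorem~\ref{th-main}, let $A\subseteq X$ be Zariski closed, and let $h\colon A\to Y$ be regular. Let $f\colon U\to Y$ be a holomorphic map on a neighborhood $U$ of $K$ such that $f=h$ on $A\cap U$ and $[f|_K]$ is algebraic. Then $f$ is a uniform limit on $K$ of rational maps that are regular on $K$ and agree with $h$ at all points of $A$ near $K$.
\end{conditions}
\end{theorem}

The proofs are given in Sections \ref{sec:2} and \ref{sec:3}. They use multivalued maps, whose values are finite local complete intersection subschemes. Theorem~\ref{th-cob} shows that cobordant multivalued maps become homotopic when enough constant values are added to both. Theorem~\ref{th-cancel} shows that regular values added in this way can be cancelled. For the rest of the introduction we take the results stated above for granted.

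By the Oka--Weil theorem, every holomorphic map $K\to\CB^m$ can be approximated by regular maps. Problem~1 of \cite{BK} asks when this is possible for other targets. For Grassmannians, Kucharz \cite{Ku} answered the question in terms of algebraic vector bundles. For curves $X$ we refer to Benoist and Wittenberg \cite{BW} and to Du, Guo and Xie \cite{DGX}. In higher dimensions, the general results known to us establish the equivalence of (a) and (b) in Theorem~\ref{th-main}. This is due to Forstneri\v c \cite{Fo1} for algebraically subelliptic targets and to Bochnak and Kucharz \cite{BK} for homogeneous ones. For retract rational targets it follows from \cite{Fo1} and a theorem of Banecki \cite{Ba1}. See also \cite{KM} for meromorphic approximation. The equivalence of (a) and (b) leaves open which homotopy classes contain a regular map. The new content of Theorem~\ref{th-main} is the implication (c)$\Rightarrow$(b), which answers that question. Our theorem does not cover those homogeneous spaces that fail to be retract rational; such spaces exist by \cite{Sa}.

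Several ingredients have their origin elsewhere. Complex cobordism was brought into the study of algebraic cycles by Totaro \cite{To}, and Banecki \cite{Ba3} used complex oriented theories to obtain obstructions in real algebraic geometry. Our use of rational retractions follows \cite{Ba1}, and Banecki \cite{Ba2} related them to interpolation in the real case. The idea that finite local complete intersections model cobordism is due, in motivic homotopy theory, to Elmanto, Hoyois, Khan, Sosnilo and Yakerson \cite{EHKSY}. We prove the topological statement that we need by Segal's scanning method \cite{Se2}.

\begin{example}\label{ex-sphere}
Let $\Sigma^n\subseteq\CB^{n+1}$ be the complex sphere $z_0^2+\dots+z_n^2=1$, where $n\ge1$. The $\MU^*$-module $\MU^*(\Sigma^{2k})$ is free on $1$ and the class $\sigma$ of the subspace given by $z_0=1$ and $z_{2j-1}=iz_{2j}$ for $1\le j\le k$. Both classes extend to the projective closure of $\Sigma^{2k}$, which is cellular. By Corollary~\ref{cor-cell}, a holomorphic map $f\colon K\to\Sigma^{2k}$ can be approximated by regular maps if and only if the single class $f^*\sigma\in\MU^{2k}(K)$ is algebraic.
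\end{example}

\begin{example}
Suppose that every class of even degree in $\MU^*(X)$ is algebraic. This holds for $X=\Sigma^n$. It also holds for semisimple adjoint orbits of connected reductive groups, which are affine bundles over flag manifolds. By Corollary~\ref{cor-cell}, \emph{every} holomorphic map from $X$ into a cellular projective manifold can then be approximated by regular maps on every compact subset of $X$.
\end{example}

The last example shows that ordinary cohomology, which provides the obstruction used in \cite[Example~1.6]{BK}, does not suffice in general.

\begin{example}
Let $K\subseteq\R^n\subseteq\CB^n$ be a compact polyhedron with the homotopy type of $\SB^5\cup_2e^6$. It is polynomially convex, and every continuous map from $K$ into $\Sigma^4$ is homotopic to a holomorphic one, see \cite[Section~1]{BK}. Choose a holomorphic map $f\colon K\to\Sigma^4$ that restricts on $\SB^5$ to the Hopf class $\eta\in\pi_5(\SB^4)$. Then $f^*$ vanishes on reduced cohomology. Since the complex $e$-invariant of $\eta$ is $1/2$, the map $f$ is nontrivial in reduced complex $K$-theory \cite{Ad}, and therefore $f^*\sigma\ne0$. As $\MU^4(\CB^n)=0$, the map $f$ cannot be approximated by regular maps.
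\end{example}

\section{Cancellation of regular values}\label{sec:2}

In this section $X$ is an affine algebraic manifold and $K\subseteq X$ is compact and holomorphically convex. We begin with two standard remarks.

The set $K$ has a basis of Stein neighborhoods. Moreover, every Zariski neighborhood of $K$ contains an affine one, in which $K$ is again holomorphically convex. Indeed, let $h_1,\dots,h_r$ define the complement of the given neighborhood. Then $\sum a_jh_j=1$ near $K$ for some holomorphic functions $a_j$. Approximating the $a_j$ by regular functions, we obtain an element of the ideal $(h_1,\dots,h_r)$ without zeros on $K$.

By Jouanolou \cite{Jo}, every algebraic manifold $V$ has an \emph{affine model} $\tilde V\to V$, that is, a torsor under an algebraic vector bundle whose total space is affine. The projection is a homotopy equivalence, and $\tilde V$ is retract rational if $V$ is. A morphism from an affine scheme into $V$ lifts to $\tilde V$, and the lifting can be prescribed on a closed subscheme. The same is true for holomorphic maps from Stein spaces. In particular, regular and holomorphic maps $K\to V$ have liftings of the same kind.

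We use the following theorem of Banecki \cite{Ba1}: \emph{every point of a retract rational algebraic manifold has a Zariski neighborhood that is a retract of a Zariski open subset of an affine space, and a retract rational projective manifold is algebraically elliptic.}

\begin{proposition}\label{prop-hom}
Let $V$ be a retract rational algebraic manifold. If a holomorphic map $f\colon K\to V$ is homotopic to a regular map $f_0\colon K\to V$, then $f$ can be approximated by regular maps.
\end{proposition}

\begin{proof}
Shrinking $X$, we may assume that $f_0$ is regular on $X$. A nonsingular projective compactification $\bar V$ of $V$ is algebraically elliptic. By the Oka principle, $f_0$ and $f$ are homotopic near $K$ through holomorphic maps into $\bar V$, see \cite[Lemma~2.11 and Remark~2.12]{BK}. Under these hypotheses, \cite[Theorem~3.1]{Fo1} asserts that $f$ is a uniform limit on $K$ of regular maps $X\to\bar V$. Those close to $f$ send $K$ into $V$.
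\end{proof}

\begin{notation}\label{not-pair}
Let $V\subseteq\CB^m$ be a Zariski closed retract rational submanifold. A \emph{retraction pair} for $V$ consists of polynomial maps $P\colon\CB^m\to\CB^m$ and $Q\colon\CB^m\to\CB$, with $Q|_V\ne0$, such that
\[
P(z)/Q(z)\in V\ \text{ if } Q(z)\ne0,\qquad P(y)=Q(y)y\ \text{ if } y\in V.
\]
By Banecki's theorem, for each $y\in V$ there is such a pair with $Q(y)\neq0$. Taylor's formula gives polynomial maps $\beta$ and $\gamma$, vanishing for $u=0$, such that
\[
Q(y+Q(y)u)=Q(y)(1+\beta(y,u)),\qquad P(y+Q(y)u)=Q(y)(y+\gamma(y,u))
\]
on $V\times\CB^m$. Thus $s=(y+\gamma)/(1+\beta)$ is a regular map from $\{1+\beta\ne0\}\subseteq V\times\CB^m$ into $V$. It is a cascade in the sense of \cite{BK}, and it satisfies
\begin{equation}\label{eq-s}
s(y,0)=y,\qquad Q(y+Q(y)u)\,s(y,u)=P(y+Q(y)u).
\end{equation}
\end{notation}

The next lemmas are purely algebraic. We write $V(B)$ for the set of points of $V$ with values in a $\CB$-algebra $B$.

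\begin{lemma}\label{lem-int}
Let $V$ be a retract rational algebraic manifold and $B$ a Noetherian $\CB$-algebra. Let $I,J$ be ideals of $B$, with $I$ contained in the Jacobson radical. If $G\in V(B)$ and $F\in V(B/J)$ agree modulo $I+J$, then there is $G'\in V(B)$ that agrees with $G$ modulo $I$ and with $F$ modulo $J$.
\end{lemma}

\begin{proof}
Lifting $G$ and $F$ compatibly to an affine model, we may assume that $V$ is closed in $\CB^m$. By Noetherian induction, we may also assume that $J\ne B$ and that the assertion holds for all ideals strictly containing $J$. A bar denotes reduction modulo $J$.

The polynomials $Q$ occurring in retraction pairs have no common zero on $V$. Hence we can choose a pair for which $q=Q(F)\in\bar B$ is not nilpotent. Choose $k\ge2$ such that $q^{k-1}$ and $q^k$ have the same annihilator. Then no nonzero element of $q^{k-1}\bar B$ is annihilated by $q$. By the Artin--Rees lemma, there is $l$ with $q^l\bar B\cap\bar I\subseteq q^k\bar I$.

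The induction hypothesis, applied to the preimage of $q^l\bar B$ in $B$, gives $G_1\in V(B)$ such that $G_1\equiv G$ modulo $I$ and $\bar G_1\equiv F$ modulo $q^l$. The components of $\bar G_1-F$ lie in $q^k\bar I$. Consequently $Q(\bar G_1)$ is $q$ times a unit, and
\[
F=\bar G_1+Q(\bar G_1)^k\bar u
\]
for some vector $u$ with components in $I$. Set $G'=s(G_1,Q(G_1)^{k-1}u)$. This is a point of $V(B)$ because the elements of $1+I$ are units, and it agrees with $G$ modulo $I$. The components of $\bar G'-F$ lie in $q^{k-1}\bar B$. By \eqref{eq-s}, we have $q\bar G'=P(F)=qF$. Hence $\bar G'=F$.
\end{proof}

\begin{lemma}\label{lem-finite}
With Notation~\ref{not-pair}, for every finite set $S\subseteq V$ there is a retraction pair such that $Q$ has no zero on $S$.
\end{lemma}

\begin{proof}
A nonsingular projective compactification of $V$ is unirational, hence rationally connected, so it contains a rational curve through $S$, see \cite[Theorem~IV.3.9]{Ko}. Compose a parametrization of this curve with a suitable polynomial $\CB^m\to\CB$. We obtain a rational map $G$ from $\CB^m$ to $V$ that is regular on $S$ and fixes each point of $S$. Now apply Lemma~\ref{lem-int}, where $B$ is the semilocal ring of $\CB^m$ at $S$, $I$ is its Jacobson radical, $J$ is the ideal of $V$, and $F$ is given by the identity of $V$. It remains to write $G'=P/Q$ with $Q$ nonvanishing on $S$.
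\end{proof}

\begin{notation}
For an algebraic manifold $M$ with $\dim M\ge2$, let $\HC_d(M)$ be the open part of the Hilbert scheme of $M$ that parametrizes local complete intersection subschemes of length $d$. The union of disjoint subschemes is denoted by $\sqcup$.
\end{notation}

\begin{lemma}\label{lem-hilb}
The scheme $\HC_d(M)$ is an algebraic manifold. It is retract rational if $M$ is retract rational, and simply connected if $M$ is simply connected.
\end{lemma}

\begin{proof}
A finite local complete intersection in $M$ is unobstructed, and it becomes reduced when generic small constants are added to its local equations. Hence $\HC_d(M)$ is nonsingular, and it contains the irreducible manifold $C_d(M)$ of $d$-element subsets of $M$ as a dense Zariski open subset.

Let $M'\to O\to M'$ be a factorization of the identity, where $M'\subseteq M$ and $O\subseteq\CB^k$ are nonempty and Zariski open. Passing to symmetric powers, we see that $C_d(M')$ is a retract of a Zariski open subset of $C_d(\CB^k)$. The manifold $C_d(\CB^k)$ is rational \cite{Ma}. Applying Banecki's theorem to it at a point in the image of $C_d(M')$, we conclude that $C_d(M')$ is retract rational.

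If $M$ is simply connected, then $\pi_1(C_d(M))$ is the symmetric group, and it maps onto $\pi_1(\HC_d(M))$. Let $d\ge2$. In local coordinates, consider the subschemes $\{w_1^2=t,\ w_2=w_3=\dots=0\}$ for $|t|\le\varepsilon$, each together with $d-2$ fixed points. They form a disc in $\HC_d(M)$ whose boundary represents a transposition. Thus $\pi_1(\HC_d(M))$ is trivial.
\end{proof}

The following lemma is the main step of this section.

\begin{lemma}\label{lem-lift}
Let $M\subseteq\CB^m$ be a Zariski closed retract rational submanifold with $\dim M\geq2$. Let $B$ be a Noetherian $\CB$-algebra, and let $I$ be an ideal in its Jacobson radical such that $B/I$ is finitely generated over $\CB$. Let $\bar y\in M(B/I)$, $Z\in\HC_e(M)(B)$ and $Z'\in\HC_{e+1}(M)(B)$ satisfy $Z'=\bar y\sqcup Z$ modulo $I$. Then $\bar y$ lifts to a point of $M(B)$.
\end{lemma}

\begin{proof}
By Noetherian induction, we may assume that $B\ne0$ and that the assertion holds for all proper quotients of $B$. For each associated prime of $B$, choose a maximal ideal containing it. These maximal ideals contain $I$, so their residue fields are $\CB$. By Lemma~\ref{lem-finite}, there is a retraction pair $(P,Q)$ for $M$ such that $Q$ has no zero on the fibers of $Z'$ over them.

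Write $\Nm_Z$ and $\Tr_Z$ for the norm and trace of the finite locally free $B$-algebra of $Z$. The element $n=\Nm_Z(Q)$ belongs to none of the chosen maximal ideals, so it is not a zero divisor. By the Artin--Rees lemma, there is $l$ such that the ideal $J=n^lB$ satisfies $I\cap J\subseteq n^2I$. The induction hypothesis provides $y_J\in M(B/J)$ that agrees with $\bar y$ modulo $I+J$. It is disjoint from $Z$, as one checks at closed points. By Lemmas \ref{lem-int} and \ref{lem-hilb}, we can alter $Z'$, without changing it modulo $I$, so that $Z'=y_J\sqcup Z$ modulo $J$. The inclusion $Z\subseteq Z'$ now holds modulo $I$ and modulo $J$. Hence it holds modulo $I\cap J$, and therefore modulo $n^2I$. As before, $n'=\Nm_{Z'}(Q)$ is not a zero divisor.

Let $\hat B$ be the $I$-adic completion of $B$. It is faithfully flat over $B$. Since idempotents lift, over $\hat B$ we have
\[
Z'=\hat y\sqcup\hat Z,
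\]
where $\hat y\in M(\hat B)$ lifts $\bar y$ and $\hat Z$ has degree $e$. Modulo $n^2I\hat B$, the subscheme $Z$ lies in $Z'$ and is disjoint from $\hat y$. So it lies in $\hat Z$, and equals $\hat Z$ because the degrees agree.

Let $\varphi$ be a polynomial on $\CB^m$. Then $\Tr_Z(\varphi/Q)=t/n$, where $t\in B$ is the trace of the product of $\varphi$ and the adjugate of multiplication by $Q$. Likewise $\Tr_{\hat Z}(\varphi/Q)=\hat t/\hat n$. These constructions commute with base change, so $\hat t\equiv t$ and $\hat n\equiv n$ modulo $n^2I\hat B$. In particular $\hat n$ is $n$ times a unit, and
\[
\frac{\hat t}{\hat n}-\frac tn=\frac{\hat tn-t\hat n}{n\hat n}\in I\hat B.
\]
Set $q=Q(\hat y)$, so that $n'=q\hat n$. We have shown that the element
\[
\delta(\varphi)=\Tr_{Z'}(\varphi/Q)-\Tr_Z(\varphi/Q)\in B[1/nn']
\]
satisfies $\delta(\varphi)\in\varphi(\hat y)/q+I\hat B$. Thus $\delta(1)$ is a unit of $\hat B[1/nn']$, and hence of $B[1/nn']$. Let $y_1,\dots,y_m$ be the coordinates on $\CB^m$. The vector
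\[
z=\delta(1)^{-1}\bigl(\delta(y_1),\dots,\delta(y_m)\bigr)
\]
has components in $B[1/nn']$, and it has the form $\hat y+qu$, where the components of $u$ lie in $I\hat B$. The element $Q(z)=q(1+\beta(\hat y,u))$ is again a unit of $B[1/nn']$. By \eqref{eq-s},
\[
P(z)/Q(z)=s(\hat y,u)\in M(\hat B).
\]
The components of this point lie in $B[1/nn']\cap\hat B$, which equals $B$ by faithful flatness. The point is congruent to $\hat y$ modulo $I\hat B$, so it lifts $\bar y$.
\end{proof}

We can now return to approximation.

\begin{theorem}\label{th-cancel}
Let $M$ be a retract rational affine manifold with $\dim M\ge2$. Let $f\colon K\to M$ be holomorphic and $g\colon K\to\HC_e(M)$ regular, with $f(x)\notin g(x)$ for all $x\in K$. If $f\sqcup g\colon K\to\HC_{e+1}(M)$ is homotopic to a regular map, then $f$ can be approximated by regular maps.
\end{theorem}

\begin{proof}
The pairs $(Z',Z)$ with $Z\subseteq Z'$ form a closed subscheme of $\HC_{e+1}(M)\times\HC_e(M)$. The ideal of $Z$ in $Z'$ has length one, and its support $y$ depends regularly on the pair. Hence the pairs $(y\sqcup Z,Z)$ form a locally closed subvariety $D$, with a regular map $y\colon D\to M$. Choose a Zariski open subset $V$ of the product that contains $D$ as a closed subset. Let $\tilde V\to V$ be an affine model, $\tilde D$ the preimage of $D$, and $I_0$ the ideal of $\tilde D$ in the coordinate ring $\OC(\tilde V)$. We apply Lemma~\ref{lem-lift} to $B=(1+I_0)^{-1}\OC(\tilde V)$, to $I=I_0B$, and to the two universal families. It shows that $y\colon\tilde D\to M$ extends to a regular map $\rho\colon O\to M$ on a Zariski neighborhood $O\subseteq\tilde V$ of $\tilde D$.

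The holomorphic map $F=(f\sqcup g,g)$ sends $K$ into $D$. By Proposition~\ref{prop-hom} and Lemma~\ref{lem-hilb}, it can be approximated by regular maps, and so it is homotopic \emph{in $V$} to a regular map. It follows that a holomorphic lifting $\tilde F\colon K\to\tilde V$ of $F$ is homotopic to a regular map. By Proposition~\ref{prop-hom} again, $\tilde F$ is a uniform limit of regular maps $F_j\colon K\to\tilde V$. For large $j$ we have $F_j(K)\subseteq O$, and the regular maps $\rho\circ F_j$ converge to $\rho\circ\tilde F=f$.
\end{proof}

\section{Cobordism of multivalued maps}\label{sec:3}

Up to and including Theorem~\ref{th-cob}, $Y\subseteq\CB^m$ is a simply connected Zariski closed submanifold and $U$ is a Stein manifold. We identify $\CB^N$ with $\CB^N\times\{0\}\subseteq\CB^{N+1}$, and always take $N\ge2$.

\begin{definition}\label{def-multi}
A \emph{multivalued map} of degree $d$ from $U$ to $Y$ is a pair $(Z,g)$, where $Z\subseteq U\times\CB^N$ is a closed complex submanifold of pure codimension $N$ that is finite of degree $d$ over $U$, and $g\colon Z\to Y$ is holomorphic.
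\end{definition}

The projection $Z\to U$ is flat, and its fibers are local complete intersections. Embedding them in $\CB^N\times Y$ by means of $g$, we obtain a holomorphic \emph{classifying map}
\[
c\colon U\to\HC_d(\CB^N\times Y).
\]

By the Docquier--Grauert theorem \cite[Theorem~3.3.3]{Fo2}, $Z$ has a holomorphic tubular neighborhood in $U\times\CB^N$. On it we have a holomorphic vector bundle $\nu$ of rank $N$, the pullback of the normal bundle, and its tautological section $\varphi$, which vanishes transversally along $Z$. We extend $g$ holomorphically to this neighborhood. We also realize $\nu$ as the image of a holomorphic idempotent matrix $\Pi$, which is possible because $Z$ is Stein.

Let $T\subseteq U$ be a nonempty compact polyhedron, and let $\MU(N)$ be the Thom space of the universal complex vector bundle of rank $N$. The Pontryagin--Thom construction gives a map
\[
T_+\wedge\SB^{2N}\to\MU(N)\wedge Y_+,
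\]
described near $Z$ by $(\nu,\varphi,g)$. Two multivalued maps are \emph{cobordant over $T$} if their Pontryagin--Thom maps are homotopic for large $N$.

\begin{notation}\label{not-gamma}
Let $\HC_d$ be the direct limit over $N$ of the spaces $\HC_d(\CB^N\times Y)$, and let $\HC=\coprod_{d\ge0}\HC_d$. For a finite pointed set $S$, let $\AC(S)\subseteq\HC^{S\setminus\{*\}}$ be the space of tuples of pairwise disjoint subschemes. A pointed map acts by taking unions over its fibers and discarding the subschemes sent to the base point. This makes $\AC$ a $\Gamma$-space in the sense of Segal \cite{Se1}, and we prolong it to pointed spaces in the usual way.

Write $\SB^k=[0,1]^k/\partial[0,1]^k$. A point of $\AC(\SB^k)$ is an element of $\HC$ with a label in $\SB^k$ attached to each point of its support, the points labeled by the base point being discarded. A map into $\AC(\SB^k)$ is continuous if locally it is the union of finitely many disjoint continuous families of subschemes, each family carrying one continuously varying label. Let
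\[
\kappa\colon\HC\to\Omega^k\AC(\SB^k)
\]
be the canonical map: $\kappa(Z)(\ell)$ is the subscheme $Z$ with all labels equal to $\ell$.
\end{notation}

\begin{lemma}\label{lem-gc}
Let $k\ge1$, and let $c_0,c_1\colon T\to\HC_d(\CB^N\times Y)$ be continuous maps such that $\kappa\circ c_0$ and $\kappa\circ c_1$ are homotopic. Then there are $N'>N$ and a finite set $C\subseteq(\CB^{N'}\setminus\CB^N)\times Y$ such that $c_0\sqcup C$ and $c_1\sqcup C$ are homotopic in $\HC_{d+|C|}(\CB^{N'}\times Y)$.
\end{lemma}

\begin{proof}
A compact family of tuples of subschemes involves only finitely many coordinates. Translate the $j$th subscheme by $jt$ in a new coordinate. The subschemes are then disjoint for every $t>0$. This shows that $\AC(S)\to\HC^{S\setminus\{*\}}$ is a weak equivalence, so the $\Gamma$-space $\AC$ is special. Its degeneracy maps are inclusions of unions of connected components, and hence cofibrations.

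By Segal's theorem \cite{Se1} and the group completion theorem \cite{MS}, $\kappa$ is therefore a map of $H$-spaces that induces an isomorphism
\[
H_*(\HC;\Z)[\pi_0(\HC)^{-1}]\cong H_*(\Omega^k\AC(\SB^k);\Z).
\]
By Lemma~\ref{lem-hilb}, each $\HC_d$ is connected and simply connected. So the mapping telescope of the maps $\HC_d\to\HC_{d+1}$ given by adding a point is simply connected, and it maps by a homology equivalence to a component of the loop space. That component has abelian fundamental group and $H_1=0$. Hence the map is a weak equivalence, and $c_0$ and $c_1$ are homotopic in the telescope. Since $T$ is compact, they are homotopic after finitely many points are added, through a homotopy that involves finitely many coordinates. Finally, on disjoint subschemes the $H$-space addition is homotopic to the union.
\end{proof}

We also need a well-known fact due to Tougeron, whose short proof we recall. Let $J_l$ be the space of $l$-jets of holomorphic germs $F\colon(\CB^N,0)\to(\CB^N,0)$. Let $\Theta_l\subseteq J_l$ be the algebraic subset defined by $\dim\CB\{w\}/((F)+\mathfrak m^{l+1})>l$. It is invariant under linear changes of the target coordinates.

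\begin{lemma}\label{lem-jets}
A germ $F$ has an isolated zero of multiplicity at most $l$ if and only if its $l$-jet is not in $\Theta_l$. The codimension of $\Theta_l$ tends to infinity with $l$.
\end{lemma}

\begin{proof}
If $\dim\CB\{w\}/((F)+\mathfrak m^{l+1})\le l$, then two consecutive ideals among the $(F)+\mathfrak m^j$, $0\le j\le l+1$, coincide. Hence $\mathfrak m^l\subseteq(F)$ by Nakayama's lemma, and the first assertion follows. In particular, for $l'>l$ the set $\Theta_{l'}$ lies in the preimage of $\Theta_l$. If $F$ is a polynomial map of degree at most $l$, then $F+(w_1^{l+1},\dots,w_N^{l+1})$ has finitely many zeros. So for large $l'$ the set $\Theta_{l'}$ does not contain the preimage of any irreducible component of $\Theta_l$, and its codimension is strictly larger than that of $\Theta_l$.
\end{proof}

\begin{theorem}\label{th-cob}
Let $(Z_0,g_0)$ and $(Z_1,g_1)$ be multivalued maps from $U$ to $Y$ that are cobordant over $T$. Then they have the same degree, and their classifying maps $c_0,c_1$ satisfy the conclusion of Lemma~\ref{lem-gc} on $T$.
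\end{theorem}

\begin{proof}
Increase $N$ so that the Pontryagin--Thom maps are homotopic, and set $k=2N$. It suffices to prove that $\kappa\circ c_0$ and $\kappa\circ c_1$ are homotopic on $T$. This also gives the equality of degrees, because the degree determines the component of $\Omega^k\AC(\SB^k)$. Let $\nu_i,\varphi_i,g_i,\Pi_i$ be the holomorphic data near $Z_i$ described after Definition~\ref{def-multi}.

\smallskip\noindent\emph{Step 1. Holomorphic equations along the cobordism.}
Set $\Lambda=T\times[0,1]\times\CB^N$, and denote its points by $b=(x,t,v)$. Take a homotopy between the Pontryagin--Thom maps that is stationary for $t\le1/3$ and for $t\ge2/3$. On an open set $O\subseteq\Lambda$ it defines a complex vector bundle $\nu$ of rank $N$, a continuous section $\varphi$ of $\nu$ with compact zero set $W$, and a continuous map $g\colon O\to Y$. After shrinking $O$ around $W$, we may assume that these data are $(\nu_0,\varphi_0,g_0)$ for $t\le1/3$ and $(\nu_1,\varphi_1,g_1)$ for $t\ge2/3$.

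Choose continuous functions $\chi_0,\chi_1$ on $[0,1]$, supported in $[0,1/3)$ and $(2/3,1]$ respectively, with $\chi_i(i)=1$. Choose also a holomorphic retraction $r$ of a neighborhood of $Y$ in $\CB^m$ onto $Y$. For $b\in O$ and small $w\in\CB^N$, set
\begin{align*}
E_b(w)&=\sum_{i=0,1}\chi_i(t)\,\Pi_i(x,v)\bigl(\varphi_i(x,v+w)-\varphi_i(x,v)\bigr)\in\nu_b,\\
G_b(w)&=r\Bigl(g(b)+\sum_{i=0,1}\chi_i(t)\bigl(g_i(x,v+w)-g_i(x,v)\bigr)\Bigr)\in Y.
\end{align*}
These maps are holomorphic in $w$. For small $w$, the matrix $\Pi_i(x,v)$ maps the fiber of $\nu_i$ at $(x,v+w)$ isomorphically onto the fiber at $(x,v)$. Hence, if $t=i\in\{0,1\}$, the equation $\varphi(b)+E_b(w)=0$ defines the fiber of $Z_i$ over $x$ near $v$, with its scheme structure, in the coordinate $w$.

Choose $l$ larger than both degrees, and so large that $J_l\setminus\Theta_l$ is $(\dim\Lambda)$-connected. This is possible by Lemma~\ref{lem-jets}. Let $e_b$ be the $l$-jet of $E_b$, regarded as a polynomial map $\CB^N\to\nu_b$. It lies outside $\Theta_l$ if $b\in W$ and $t\in\{0,1\}$. Shrinking $O$ once more, we may assume this for all $b\in O$ with $t\in\{0,1\}$. By obstruction theory, the bundle over $O$ with fiber $J_l\setminus\Theta_l$ associated with $\nu$ has a section $b\mapsto e'_b$ that equals $e_b$ for $t\in\{0,1\}$. Set
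\[
F_b=\varphi(b)+E_b+e'_b-e_b.
\]
Then $F_b(0)=\varphi(b)$, and the origin is an isolated zero of $F_b$ for every $b\in W$.

\smallskip\noindent\emph{Step 2. A family of finite subschemes.}
For $b_0\in W$, choose a small ball about the origin on whose boundary $F_{b_0}$ has no zero. For $b$ near $b_0$, the zeros of $F_b$ in this ball form a compact analytic set, which is finite. Since $W$ is compact, there are a compact neighborhood $L\subseteq O$ of $W$ and a cube
\[
D=\{w:|w_j|\le2\varepsilon\text{ for }j=1,\dots,k\}
\]
such that, for all $b\in L$, the maps $F_b$ and $G_b$ are defined near $D$ and $F_b$ has finitely many zeros in $D$. Here and below, the subscript $j$ refers to the real coordinates of $\CB^N=\R^k$. The section $\varphi$ has no zero on the frontier of $L$ in $\Lambda$. Decreasing $\varepsilon$, we may thus assume that $F_b$ has no zero in $D$ when $b$ lies on this frontier.

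For $b\in L$, let $\xi_b\subseteq\CB^N\times Y$ be the image of the zero scheme of $F_b$ in $D$ under the embedding $w\mapsto(v+w,G_b(w))$. For $b\notin L$, let $\xi_b$ be empty. If $\varepsilon$ is small enough, then
\begin{equation}\label{eq-ends}
\xi_{(x,i,v)}\text{ is the part of }c_i(x)\text{ lying over }v+D,\quad\text{for all }x\in T,\ v\in\CB^N,\ i=0,1.
\end{equation}

We claim that if $R\subseteq D$ is an open box and $F_{b_0}$ has no zero on $\partial R$, then the part of $\xi_b$ over $v+R$ is a continuous function of $b$ near $b_0$, with values in $\HC$. Trivialize $\nu$ near $b_0$. The length $\mu$ of this part is locally constant. On the space of polynomials of degree at most $\mu$ on $\CB^N\times\CB^m$, consider the bilinear form that sends $(\psi,\psi')$ to the sum of the Grothendieck residues in $R$ of $(\psi\psi')(v+w,G_b(w))$ with respect to $F_b$. It depends continuously on $b$. By local duality it has rank $\mu$, and its null space consists of the polynomials that vanish on our subscheme; see \cite[Chapter~5, Section~1]{GH} for both facts. So these spaces of polynomials vary continuously. They define an embedding of the Hilbert scheme in a Grassmannian, which proves the claim.

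\smallskip\noindent\emph{Step 3. Labels.}
For $1\le j\le k$ and $|a|<\varepsilon$, let $O_{j,a}$ be the set of all $b=(x,t,v)\in\Lambda$ such that $z_j-v_j\ne a$ for every point $(z,y)$ of $\xi_b$ and, if $t=i\in\{0,1\}$, also for every point $(z,y)$ of $c_i(x)$. For fixed $j$, these sets form an open cover of $\Lambda$. Choose a locally finite partition of unity $(\lambda_{j,a})_a$ with $\operatorname{supp}\lambda_{j,a}\subseteq O_{j,a}$. Give the point $(z,y)$ of $\xi_b$ the label $\ell(b,z)\in[0,1]^k$, where
\[
\ell_j(b,z)=\sum_{a>z_j-v_j}\lambda_{j,a}(b).
\]
This defines a map $\Psi\colon\Lambda\to\AC(\SB^k)$, equal to the base point outside a compact subset of the interior of $L$.

To check continuity at $b_0\in L$, consider the finitely many hyperplanes $\{w_j=a\}$ for which $b_0\in\operatorname{supp}\lambda_{j,a}$. The other functions $\lambda_{j,a}$ vanish near $b_0$. The bounded components of the complement of these hyperplanes are boxes $R\subseteq D$ to which the claim of Step~2 applies. For $b$ near $b_0$, all points of $\xi_b$ over $v+R$ have the same label, and this label is continuous in $b$. A point lying over none of the boxes has some $\ell_j$ equal to $0$ or $1$, and is discarded. So $\Psi$ is continuous. We regard it as a homotopy of maps $\Psi_t\colon T\to\Omega^k\AC(\SB^k)$, the loop variable being $v\in\R^k\cup\{\infty\}$.

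Let $i\in\{0,1\}$. By \eqref{eq-ends}, $\Psi(x,i,v)$ is the whole subscheme $c_i(x)$ with the labels $\ell((x,i,v),z)$, because the points not lying over $v+D$ are discarded. By the definition of the sets $O_{j,a}$, locally in $(x,v)$ the family $c_i(x)$ splits into disjoint continuous families, each with one continuous label in $[0,1]^k$. Set $\ell^0_j(v)=\min(1,\max(0,v_j))$. The labels $(1-\tau)\ell+\tau\ell^0$, for $0\le\tau\le1$, have the same splitting property. If $|v_j|$ is large, then $\ell_j$ and $\ell_j^0$ are both $0$ or both $1$. Hence these labels define a homotopy of maps $T\to\Omega^k\AC(\SB^k)$. It joins $\Psi_i$ to $\kappa\circ c_i$, where $\R^k\cup\{\infty\}$ is identified with $\SB^k$ by the homotopy equivalence $\ell^0$. Thus $\kappa\circ c_0$ and $\kappa\circ c_1$ are homotopic.
\end{proof}

It remains to represent algebraic classes by multivalued maps. We use two results about a projective manifold $M$. By Koll\'ar and Voisin \cite{KV}, the Chow groups of $M$ are generated by pushforwards of products of divisor classes under flat regular maps from projective manifolds. By Levine and Morel \cite{LM}, the algebraic cobordism $\Omega_*(M)$ is a nonnegatively graded module over $\mathbb L=\Omega_*(\mathrm{point})$, and $\Omega_*(M)\otimes_{\mathbb L}\Z$ is the Chow group of $M$. Moreover, $\Omega_*(M)$ maps onto the group of algebraic classes in $\MU^*(M)$, compatibly with pushforwards and first Chern classes.

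\begin{lemma}\label{lem-move}
Let $X$ be an algebraic manifold of dimension $n$, and $Y$ a projective manifold of dimension $p$. Then $\MU^{2p}_{\alg}(X\times Y)$ is generated by the classes of regular maps $Z\to X\times Y$, where $Z$ is an algebraic manifold of dimension $n$ that is finite over $X$.
\end{lemma}

\begin{proof}
Algebraic classes extend to compactifications, so we may assume that $X$ is projective. By the two results above and the graded Nakayama lemma, the $\mathbb L$-module $\Omega_*(X\times Y)$ is generated by flat pushforwards of products of first Chern classes of line bundles. A coefficient in $\mathbb L$ is an integral combination of classes of projective manifolds, and each of these can be absorbed as a factor of the source of the flat map. So it suffices to treat the classes
\[
\pi_*\bigl(c_1(L_1)\cdots c_1(L_r)\bigr),
\]
where $\pi\colon V\to X\times Y$ is regular, $V$ is a projective manifold of dimension $n+r$ whose fibers over $X$ have dimension at most $r$, and the $L_j$ are line bundles on $V$. We argue by induction on $r$. If $r=0$, then $V$ is finite over $X$.

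Let $r\ge1$, and let $H$ be a very ample line bundle on $V$. By the formal group law, $c_1(L_r\otimes H^j)\in\MU^2(V)$ is a power series in the nilpotent classes $c_1(L_r)$ and $c_1(H)$. Each coefficient is a polynomial function of $j$, as one sees from the logarithm of the formal group law over the torsion free ring $\MU^*$. Hence some iterated difference of the function $j\mapsto c_1(L_r\otimes H^j)$ vanishes. It follows that $c_1(L_r)$ is an integral combination of classes $c_1(L_r\otimes H^j)$ with $j$ as large as we wish.

For large $j$, the bundle $L_r\otimes H^j$ is very ample, and vanishing on a subvariety of positive dimension imposes more than $n$ linear conditions on its sections, whatever the subvariety. The $r$-dimensional components of the fibers of $V\to X$ form a family of dimension at most $n$. So the zero set $V'$ of a general section is nonsingular and contains none of these components. By the projection formula,
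\[
\pi_*\bigl(c_1(L_1)\cdots c_1(L_{r-1})\,c_1(L_r\otimes H^j)\bigr)=(\pi|_{V'})_*\bigl(c_1(L_1|_{V'})\cdots c_1(L_{r-1}|_{V'})\bigr),
\]
and the induction hypothesis applies to the components of $V'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Sufficiently close maps $K\to Y$ are homotopic, so (a) implies (b). The graph of a regular map on a Zariski neighborhood $X'$ of $K$ defines an algebraic class on $X'\times Y$, which extends to $X\times Y$. So (b) implies (c).

Assume (c). By Lemma~\ref{lem-move}, there are nonsingular varieties $Z^+$ and $Z^-$ of pure dimension $\dim X$, finite over $X$, and regular maps $g^\pm\colon Z^\pm\to Y$ such that
\begin{equation}\label{eq-class}
[f]+[Z^-]=[Z^+]\quad\text{in }\MU^{2p}(U\times Y).
\end{equation}
Here $U$ is a Stein neighborhood of $K$ on which $f$ is holomorphic. Let $\tilde Y\to Y$ be an affine model. It is simply connected, because $Y$ is projective and unirational \cite{Sr}. The varieties $Z^\pm$ are affine. Lift $f$ to a holomorphic map $\tilde f\colon U\to\tilde Y$, and lift $g^\pm$ to regular maps into $\tilde Y$. Embed $Z^\pm$ over $X$ as closed subvarieties of $X\times\CB^N$ that do not meet $X\times\{0\}$. Together with the liftings, the submanifolds
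\[
Z_0=(U\times\{0\})\sqcup Z^-|_U,\qquad Z_1=Z^+|_U
\]
define two multivalued maps from $U$ to $\tilde Y$.

Choose a compact polyhedron $T$ with $K\subseteq T\subseteq U$. Since $Y$ is a compact complex manifold, Atiyah duality and the Thom isomorphism identify $\MU^{2p}(T\times Y)$ with
\[
\varinjlim_N\,[T_+\wedge\SB^{2N},\MU(N)\wedge Y_+],
\]
and the class of $Z_i$ corresponds to its Pontryagin--Thom map. In this group we may replace $Y$ by the homotopy equivalent space $\tilde Y$. By \eqref{eq-class}, our two multivalued maps are therefore cobordant over $T$.

Theorem~\ref{th-cob} now gives $N'$ and a finite subset $C$ of $M=\CB^{N'}\times\tilde Y$ such that $c_0\sqcup C$ and $c_1\sqcup C$ are homotopic on $K$ as maps into some $\HC_{e+1}(M)$. The map $c_1\sqcup C$ is regular. The map $c_0\sqcup C$ equals $(0,\tilde f)\sqcup g$, where $g\colon X\to\HC_e(M)$ is the regular map defined by $Z^-$ and $C$. By Theorem~\ref{th-cancel}, the map $(0,\tilde f)\colon K\to M$ can be approximated by regular maps. Composing with the projection $M\to Y$, we obtain (a).
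\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-affine}]
An algebraic class in $\MU^{2p}(X\times Y)$ extends to $\CB^n\times Y$. The group $\MU^{2p}(\CB^n\times Y)=\MU^{2p}(Y)\cong\Z$ is generated by the class of a constant map. If $[f]$ is a multiple of this generator, then restriction to a point of $K$ shows that the multiple is $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-cell}]
The coefficient ring $\MU^*$ is generated by classes of projective manifolds, and $\MU^*(Y)$ is a free module over it on the classes $a_j$ of resolutions of the closures of the cells. So every class on $Y$ is algebraic. Regular maps pull algebraic classes back to algebraic classes \cite{LM}, and hence the condition is necessary. By the K\"unneth formula, the class of the diagonal of $Y$ has the form $\sum b_j\times a_j$. Thus $[f]=\sum f^*b_j\times a_j$, and the condition is sufficient by Theorem~\ref{th-main}.

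The cohomological condition is clearly necessary. Assume that it holds and that $\dim X\le5$. Stein neighborhoods of $K$ have the homotopy type of complexes of dimension at most $5$. Therefore $\MU^{2k}(K)=0$ for $k\ge3$, and $\MU^4(K)\to H^4(K;\Z)$ is an isomorphism. The module $\MU^*(Y)$ is generated by $1$, by first Chern classes of line bundles $L$, and by classes of degree at least $4$. The pullbacks of the last are algebraic by what was just said. Finally, near $K$ the bundle $f^*L$ is topologically isomorphic to an algebraic line bundle on $X$, so its first Chern class in cobordism is algebraic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-interp}]
Assume (a), and let $\tilde Y\subseteq\CB^m$ be an affine model of $Y$. Apply Lemma~\ref{lem-int} to the ring $(1+I_0)^{-1}\OC(\tilde Y\times\CB^m)$, where $I_0$ is the ideal of the diagonal of $\tilde Y$. Take for $I$ and $J$ the ideals of the diagonal and of $\tilde Y\times\tilde Y$, for $G$ the first projection, and for $F$ the second. We obtain a regular map $\rho\colon O\to\tilde Y$ on a Zariski neighborhood $O\subseteq\tilde Y\times\CB^m$ of the diagonal such that $\rho(y,z)=z$ whenever $z\in\tilde Y$.

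Given the data in (b), we may assume that $U$ is Stein. Lift $h$ to a regular map $\tilde h\colon A\to\tilde Y$, and lift $f$ to a holomorphic map $\tilde f$ that equals $\tilde h$ on $A\cap U$. By Theorem~\ref{th-main} and Proposition~\ref{prop-hom}, $\tilde f|_K$ is a uniform limit of regular maps $\varphi_j\colon K\to\tilde Y$. By Cartan's theorem~B and the Oka--Weil theorem, it is also a uniform limit on $K$ of regular maps $\psi_j\colon X\to\CB^m$ with $\psi_j|_A=\tilde h$. For large $j$ the maps $\rho(\varphi_j,\psi_j)$ are regular on $K$, and their projections to $Y$ have the required properties.

Conversely, assume (b). Embed a nonempty affine Zariski open subset $A$ of $Y$ as a closed subvariety of $X=\CB^n$, and let $h\colon A\to Y$ be the inclusion. Let $K$ be a point of $A$, and let $f$ be a local holomorphic retraction onto $A$ at this point. Then $[f|_K]$ is the class of a constant map. By (b), there is a rational map from $\CB^n$ to $Y$ that is regular at the point and restricts to the identity on a nonempty Zariski open subset of $A$. Hence $Y$ is retract rational.
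\end{proof}

\end{document}
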